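\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{exa}{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\ag}{\widehat{\mathfrak g}}
\newcommand{\n}{\mathfrak n}
\newcommand{\bU}{\mathbf U}
\newcommand{\bH}{\mathbf H}
\newcommand{\bX}{\mathbf X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{{\mathrm{re}}}
\newcommand{\im}{{\mathrm{im}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Affine Lie algebras in characteristic $p$]
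{Characters of irreducible representations of affine Lie algebras in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a Whittaker functional, we construct a free lattice in the dual of the universal Verma module of an untwisted affine Lie algebra. We deduce a character formula for the irreducible modules with restricted highest weight, valid in every characteristic $p$ greater than the Coxeter number and at every level $k$ with $k+h^\vee$ prime to $p$. The multiplicities of irreducible modules in Verma modules are the ranks of Braden--MacPherson sheaves on a moment graph for the double affine Weyl group, with one additional gluing condition along the imaginary root.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{G} Garland constructed an integral form of the enveloping algebra of an untwisted affine Lie algebra $\ag$, and a lattice in each integrable highest weight module. Reduction modulo a prime $p$ gives the Weyl module $W(\Lambda)$ and its irreducible quotient $L(\Lambda)$. The basic problem is to find the character of $L(\Lambda)$. At level one in types ADE it can be approached by vertex operators. De Concini, Kac and Kazhdan \cite{DKK} decided when the basic Weyl module is irreducible. Chari and Jing \cite{CJ} identified the lattice, in its quantum version, with a lattice of symmetric functions, and proved irreducibility at roots of unity of order prime to the Coxeter number $h$. The Gram determinants are computed in \cite{BK,T}, and the irreducible quotients at the remaining primes are studied in \cite{GL,MZ}. Much less is known at higher level. Mathieu \cite{Ma} showed that the Steinberg module, whose level is critical modulo $p$, is reducible. Lai \cite{La} found many reducible Weyl modules for primes which need not be small. We know of no general character formula in the literature, even for $\widehat{\mathfrak{sl}}_2$.

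For a finite--dimensional Lie algebra the problem is governed by the affine Weyl group. The characters are expressed through $p$--Kazhdan--Lusztig polynomials \cite{RW}, and these can be computed by the algorithm of Braden and MacPherson on a moment graph \cite{BM,FW}; see also \cite{AJS,F2}. In this paper we prove a formula of the same kind for $\ag$. Assume that $p>h$ and that the level $k$ of $\lambda$ satisfies $p\nmid k+h^\vee$. Then (Theorem \ref{main})
\[
\frac{e^\lambda}{\prod_{\gamma>0}(1-e^{-\gamma})^{\operatorname{mult}\gamma}}
=\sum_{\xi\le\lambda}\rk B(\xi)^\lambda\cdot\chi_\xi .
\]
Here $\chi_\xi$ is the irreducible character with highest weight $\xi$ of the Lie algebra $\ag$ in characteristic $p$, and it equals $\ch L(\xi)$ when $\xi$ is restricted. The free modules $B(\xi)^\lambda$ are given by a Braden--MacPherson recursion which involves only the affine root system. The identity is unitriangular, so it determines all weight multiplicities. In particular it gives $\ch L(\Lambda)$ for every dominant $\Lambda$ of level less than $p-h^\vee$.

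We follow the strategy of Soergel \cite{So} and Fiebig \cite{F1}: deform the highest weight and recover projective modules from their behaviour in codimension one. As in \cite{Ba}, Whittaker coinvariants play the role of Soergel's functor. As in the modular category $\mathcal O$ of \cite{Lo}, only the raising operators have divided powers. The new difficulty comes from the imaginary roots. They make the Shapovalov form degenerate along the whole divisor $p=0$, and there the Whittaker functor is not faithful. We show in Theorem \ref{free} that the lattice generated by the Whittaker functional is nevertheless free, using the principal Heisenberg subalgebra. We then show that passing to this lattice does not change the irreducible characters. That step uses the homogeneous Heisenberg subalgebra and the lattice of symmetric functions of \cite{CJ}.

We do not treat primes $p\le h$, levels with $p\mid k+h^\vee$, or twisted and quantum affine algebras. As in the finite--dimensional case, the multiplicities are given by a recursion and not in closed form.

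\section{The algebras $U$, $\bU$}

Let $\kk$ be an algebraic closure of $\mathbb F_p$, let $\cO$ be its ring of Witt vectors, and let $v_p$ be the valuation. Let $G$ be a split, simply connected, almost simple group over $\cO$, with Lie algebra $\g$, rank $n$, positive roots $R^+$, highest root $\theta$ and Coxeter number $h$. \emph{We assume throughout that $p>h$.} Fix Chevalley root vectors $X_\alpha$, and let $\mathfrak u$ be the span of those with $\alpha\in R^+$. Put
\[
\ag=\g[t,t^{-1}]\oplus\cO\mathbf c=\n^-\oplus\widehat{\mathfrak h}\oplus\n^+ .
\]
The simple roots are $\alpha_0,\dots,\alpha_n$ and the Chevalley generators are $e_i,f_i$. We write $Q^+\subset Q\subset P$ for the positive cone, the root lattice and the weight lattice of $\ag$, and $\delta$, $\rho$ have their usual meaning. All modules are graded by $P$, which replaces the degree derivation.

The invariant form is normalized by $(\theta,\theta)=2$. If $\nu$ has level $k$, then $(\nu+\rho,\delta)=k+h^\vee$. Since $p>h$, the form pairs opposite root spaces of $\ag$ perfectly, and $(\gamma,\gamma)$ is a unit of $\cO$ for every real root $\gamma$. Let $K(\beta)$ be the Kostant partition function of $\ag$.

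Let $U$, $U^\pm$ be the enveloping algebras of $\ag$, $\n^\pm$ over $\cO$. Let $\bU\subset U[1/p]$ be generated by the divided powers $e_i^{(r)},f_i^{(r)}$, and put $\bU^\pm=\bU\cap U^\pm[1/p]$. Let $\bH^\pm$ be the algebra generated by the coefficients of the series
\[
\mathcal P_i^\pm(\tau)=\exp\Big(\sum_{r\ge1}\frac{\alpha_i^\vee\otimes t^{\pm r}}{r}\,\tau^r\Big),\qquad 1\le i\le n .
\]
It is a tensor product of $n$ copies of the ring of symmetric functions, with the $\alpha_i^\vee\otimes t^{\pm r}$ as power sums. The next result is contained in \cite{G,Mi}.

\begin{prop}\label{garland}
The algebra $\bU$ is a Hopf algebra with a triangular decomposition, and its adjoint action preserves $\ag$ and $U$. The ordered products of divided powers of real root vectors and of one element of a basis of $\bH^\pm$ form a basis of $\bU^\pm$. \qed
\end{prop}

If a subalgebra $B$ is stable under the adjoint action of a Hopf subalgebra $A$, then $AB=BA$. In particular $U\bU^+=U^-\otimes U(\widehat{\mathfrak h})\otimes\bU^+$ is an algebra.

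Let $N\subset G[[t]]$ be the pro--unipotent radical of the Iwahori subgroup. Its Lie algebra is $\n=\mathfrak u\oplus t\g[[t]]$. It is the product of its real root subgroups and $n$ copies of the group of power series with constant term $1$. Hence Proposition \ref{garland} identifies $\bU^+$ with the distribution algebra of $N$, which is the graded dual of $\cO[N]$. We regard $\Sym(\n^-)$ as the ring of polynomial functions on $\n$.

Put $e=e_0+\dots+e_n$ and $E=X_{-\theta}+X_{\alpha_1}+\dots+X_{\alpha_n}$. We need the following standard facts. Part (ii) goes back to Kostant \cite{Ko}; for $p>h$ see \cite{J,RLYG,Ri}.

\begin{prop}\label{kostant}
\begin{enumerate}
\item[(i)] The ring $\cO[\g]^G$ is freely generated by homogeneous elements $\phi_1,\dots,\phi_n$ of degrees $d_1\le\dots\le d_{n-1}<d_n=h$, and $\sum d_i=|R^+|+n$. Their common zeros in $\g_\kk$ are the nilpotent elements.
\item[(ii)] The element $E$ is regular semisimple modulo $p$. Its centralizer is a split maximal torus $T$, and $\g=\operatorname{Lie}T\oplus[\g,E]$. The differentials $d\phi_i(E)$ vanish on $[\g,E]$ and form a basis of $(\operatorname{Lie}T)^*$.
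\item[(iii)] There are finitely many nilpotent orbits in $\g_\kk$. Each admits an equivariant morphism to a partial flag variety, which sends an element to a parabolic subalgebra whose nilradical contains it. \qed
\end{enumerate}
\end{prop}

Finally, we recall the principal realization. Let $\zeta\in\cO$ be a primitive $h$--th root of unity. Let $\sigma$ be the inner automorphism of $\g$ which multiplies $X_\alpha$ by $\zeta^{\hgt\alpha}$, and let $\g_m$ be its eigenspace for $\zeta^m$. Put $t=w^h$ and rescale $X_\alpha$ by $w^{\hgt\alpha}$. This identifies $\n$ with $\prod_{m\ge1}w^m\g_m$, the element $e$ with $wE$, and $N$ with
\[
\{g\in G[[w]]: g(0)=1,\ g(\zeta w)=\sigma g(w)\}.
\]
The derivation $\partial=w\,d/dw$ multiplies each root vector by the height of its root.

\section{The Whittaker lattice of a Verma module}

In this section we recall the Shapovalov determinant, define the Whittaker lattice, and prove that it is free. There is no restriction on the level.

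Let $\cR=\cO[x_0,\dots,x_n]$, and put $x_\beta=\sum b_ix_i$ for $\beta=\sum b_i\alpha_i$. Let $x:\widehat{\mathfrak h}\to\cR$ be the weight with $(x,\beta)=x_\beta$. For $\nu\in P$, let $M(\nu)=\cR\otimes U^-v_\nu$ be the Verma module generated in degree $\nu$ by a vector of weight $\nu+x$. It is stable under $\bU^+$, because $uyv_\nu=(\ad(u)y)v_\nu$ for $u\in\bU^+$ and $y\in U$.

The linear form $(e,\cdot)$ is a character of $\n^-$. It extends to a character $\psi$ of $U^-$, and so gives an $\cR$--linear map $\psi:M(\nu)\to\cR$. Fix $\mu\in P$, let $\nu\ge\mu$, and write $\beta=\nu-\mu$. Define
\[
\langle u,y\rangle_\nu=\psi(uyv_\nu)\in\cR,\qquad u\in\bU^+,\ y\in U^-_{-\beta}.
\]
For $u\in\bU^+_\gamma$ this vanishes unless $\gamma\le\beta$, and for $\gamma=\beta$ it is the Shapovalov pairing. Put
\[
\ell_{\gamma,r}=x_\gamma+(\nu+\rho,\gamma)-\tfrac r2(\gamma,\gamma),\qquad
\kappa=x_\delta+(\nu+\rho,\delta).
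\]
With $\gamma$ running over the positive real roots and $j,r$ over the positive integers, set
\[
\Xi^\re=\prod_{\gamma,r}\ell_{\gamma,r}^{K(\beta-r\gamma)},\qquad
\Xi^\im=\prod_{j,r}(j\kappa)^{nK(\beta-rj\delta)},\qquad
\Xi^0=\prod_{j}(j\kappa)^{K(\beta-j\delta)} .
\]
The following is the determinant formula of Kac and Kazhdan \cite{KK}.

\begin{thm}\label{KK}
The determinant of the pairing on $U^+_\beta\times U^-_{-\beta}$ is a nonzero constant multiple of $\Xi^\re\Xi^\im$. \qed
\end{thm}

From now on determinants are taken up to units of $\cO$.

\begin{lem}\label{const}
The constant in Theorem \ref{KK} is $F^\re F^\im$, where
\[
F^\re=\prod_{\gamma,r}r^{K(\beta-r\gamma)},\qquad F^\im=\prod_{j,r}r^{nK(\beta-rj\delta)} .
\]
The determinant of the pairing on $\bU^+_\beta\times U^-_{-\beta}$ is $\Xi^\re\Xi^\im$.
\end{lem}

\begin{proof}
Use PBW monomials in dual bases of $\n^\pm$. Monomials of lengths $l,l'$ pair to a polynomial of degree at most $\min(l,l')$. For $l=l'$ the terms of degree $l$ form a diagonal matrix, whose entry at a monomial with roots $\gamma_s$ and exponents $m_s$ is $\prod m_s!\,x_{\gamma_s}^{m_s}$. So the constant is the product of all the $m_s!$. A given basis vector of weight $\gamma$ has exponent at least $r$ in $K(\beta-r\gamma)$ monomials, and the first claim follows.

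A monomial symmetric function whose parts have multiplicities $m_s$ is the corresponding product of power sums divided by $\prod m_s!$, plus shorter products. By Proposition \ref{garland}, replacing $U^+$ by $\bU^+$ therefore divides the determinant by $F^\re F^\im$.
\end{proof}

The \emph{Whittaker lattice} $\cW^\nu\subset\Hom_\cR(M(\nu)_\mu,\cR)$ is the $\cR$--span of the functionals $\langle u,\cdot\rangle_\nu$, $u\in\bU^+$. The Shapovalov pairing gives an injection
\[
\iota_\nu:\cR\otimes\bU^+_\beta\longrightarrow\cW^\nu ,
\]
whose cokernel we call $C_\nu$. We can now state the main result of this section.

\begin{thm}\label{free}
The $\cR$--module $\cW^\nu$ is free of rank $K(\beta)$, and $\det\iota_\nu=\Xi^\re\Xi^0$.
\end{thm}

\begin{rem}
Thus the imaginary roots contribute to $\det\iota_\nu$ as if there were a single one, of multiplicity one. The principal Heisenberg subalgebra, which accounts for this below, was used in a related way in characteristic zero by Slofstra \cite{Sl}.
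\end{rem}

The proof occupies the remainder of the section. The Casimir operator bounds $C_\nu$ from above, and a computation in $\Sym(\n^-)$ shows that the bound is attained.

Call a finite set $J\subset\mu+Q^+$ a \emph{lower set} if $\mu\le\xi\le\nu\in J$ implies $\xi\in J$. Let $\mathcal E_J=\bigoplus_{\nu\in J}\cR\otimes\bU^+_{\nu-\mu}$, regarded as a quotient of $\cR\otimes\bU^+$. The map
\begin{equation}\label{embed}
\mathcal E_J\longrightarrow\bigoplus_{\nu\in J}\cW^\nu,\qquad u\mapsto(\langle u,\cdot\rangle_\nu)_\nu
\end{equation}
is triangular with diagonal entries $\iota_\nu$, so it is injective. Denote its image by $\Gamma_J$. Put $c_\nu=x_{\nu-\mu}+\frac12|\nu+\rho|^2-\frac12|\mu+\rho|^2$. Then
\begin{equation}\label{cdiff}
c_\nu-c_{\nu-r\gamma}=r\,\ell_{\gamma,r},\qquad c_\nu-c_{\nu-j\delta}=j\kappa .
\end{equation}
Let $c$ be the operator which multiplies $\cW^\nu$ by $c_\nu$.

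\begin{lem}\label{casimir}
The module $\Gamma_J$ is stable under $c$. Its localization at the prime ideal $(p)$ is stable under projection onto the components indexed by any coset of $\Z\delta$.
\end{lem}

\begin{proof}
Consider graded modules $V$ over $\cR\otimes U\bU^+$ such that $\widehat{\mathfrak h}$ acts on $V_\xi$ by $\xi+x$, and $V_\xi=0$ for $\xi\in(\mu+Q^+)\setminus J$. They include $M(\nu)$ for $\nu\in J$. The exact functor $V\mapsto V_\mu$ is represented by the induced module $\Pi=U^-\otimes\mathcal E_J$, which is therefore projective. Its coinvariants for $(\n^-,\psi)$ are $\mathcal E_J$. The $\nu$--component of \eqref{embed} sends the class of $u\in\Pi$ to the functional $f\mapsto\psi(f(u))$ on $\Hom(\Pi,M(\nu))=M(\nu)_\mu$. Hence, if an endomorphism $\varphi$ of $\Pi$ satisfies $f\varphi=\varphi_\nu f$ for all $f:\Pi\to M(\nu)$, with scalars $\varphi_\nu$, then $(\varphi_\nu)_\nu$ preserves $\Gamma_J$. The same holds after flat base change. Half the Casimir operator \cite[Chapter 2]{K}, shifted by a constant, is defined over $\cR$ and has $\varphi_\nu=c_\nu$. This proves the first claim.

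For the second, extend scalars to the completion of the discrete valuation ring $\cR_{(p)}$. The reduction $\overline M(\nu)$ modulo $p$ has a simple head $\overline L(\nu)$. It has a Jantzen filtration, whose $i$--th term is the image of the submodule of vectors $m$ such that the top component of $U\bU^+m$ is divisible by $p^i$. The elements $\ell_{\gamma,r}$ and $\kappa$ are nonzero modulo $p$, so Lemma \ref{const} gives
\[
\sum_{i\ge1}\ch\overline M(\nu)^i=n\sum_{j,r}v_p(j)\ch\overline M(\nu-rj\delta).
\]
By induction on $\hgt(\nu-\xi)$, the module $\overline L(\xi)$ occurs in $\overline M(\nu)$ only if $\nu-\xi\in\Z\delta$.

The endomorphism ring of $\Pi$ is finite over the complete base ring. So $\Pi$ is a direct sum of projective modules, each with a unique simple quotient $\overline L(\xi)$. Such a summand has a nonzero map to $M(\nu)$ only if $\overline L(\xi)$ occurs in $\overline M(\nu)$. Take for $\varphi$ the projection onto the summands with $\xi$ in the given coset. The claim follows, since completion is faithfully flat.
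\end{proof}

Write $\Gamma_{<\nu}$ and $\Gamma_{\le\nu}$ for the modules attached to the evident lower sets. By triangularity there is a surjection $\pi_\nu:\Gamma_{<\nu}\to C_\nu$ such that
\begin{equation}\label{fibre}
\Gamma_{\le\nu}=\{(s,s_\nu)\in\Gamma_{<\nu}\oplus\cW^\nu:\ \pi_\nu(s)\text{ is the class of }s_\nu\}.
\end{equation}
If a diagonal operator preserves $\Gamma_{\le\nu}$ and vanishes at $\nu$, then $\pi_\nu$ kills its image. Let $\Gamma^\delta$ be the summand of $(\Gamma_{<\nu})_{(p)}$ supported on $\nu+\Z\delta$. Lemma \ref{casimir} gives surjections
\begin{equation}\label{surj}
\Gamma_{<\nu}/(c_\nu-c)\Gamma_{<\nu}\longrightarrow C_\nu,\qquad
\Gamma^\delta/(c_\nu-c)\Gamma^\delta\longrightarrow(C_\nu)_{(p)} .
\end{equation}

Let $\Psi$ be the matrix of $\langle\ ,\ \rangle_\nu$, with rows indexed by a weight basis of $\bigoplus_{\gamma\le\beta}\bU^+_\gamma$ and columns by the PBW basis of $U^-_{-\beta}$. Define integers $A,A'$ by $\Xi^\im/\Xi^0=\kappa^Ap^{A'}$, up to a unit.

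\begin{lem}\label{divides}
Every maximal minor of $\Psi$ is divisible by $\kappa^Ap^{A'}$.
\end{lem}

\begin{proof}
On $\Gamma_{<\nu}$ the operator $c$ has the eigenvalue $c_\xi$ with multiplicity $K(\xi-\mu)$. The linear part of $c_\nu-c_\xi$ is $x_{\nu-\xi}$, so $\kappa$ divides $c_\nu-c_\xi$ only if $\nu-\xi\in\Z\delta$. Over a discrete valuation ring the length of a cokernel is the valuation of the determinant. By \eqref{cdiff} and \eqref{surj}, the length of $C_\nu$ at each of the primes $(\kappa)$ and $(p)$ is at most the valuation of $\Xi^0$.

The least valuation of a maximal minor is the length of $\Hom_\cR(M(\nu)_\mu,\cR)/\cW^\nu$. By Lemma \ref{const}, at these two primes it is the valuation of $\Xi^\im$ minus the length of $C_\nu$.
\end{proof}

We turn to the symmetric algebra. Define $z_{i,j}\in\Sym(\n^-)$ by
\[
\phi_i(Y)=\sum_{j\ge1}z_{i,j}(Y)\,t^j,\qquad Y\in\n .
\]
These functions are $N$--invariant, and $z_{i,j}$ has degree $d_i$ and weight $-j\delta$. Let $Z$ be the set of all $z_{i,j}$ other than $z_{n,1}$. Since $\phi_i(e)=w^{d_i}\phi_i(E)$, the elements of $Z$ vanish at $e$.

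The next lemma is a form of the flatness theorem for the Iwahori Chevalley map in \cite{BKV}. We include a proof, which adapts the argument of Laumon, Faltings and Ginzburg that the global nilpotent cone is isotropic (see \cite{Gi}).

\begin{lem}\label{regular}
The $z_{i,j}$, in any order, form a regular sequence in $\Sym(\n^-)\otimes\kk$.
\end{lem}

\begin{proof}
We work over $\kk$. A finite sequence of homogeneous polynomials is regular if its restriction to a linear subspace is. Restrict the $z_{i,j}$ with $j\le dd_i$ to $V_d=\mathfrak u\oplus t\g\oplus\dots\oplus t^d\g$. Their zero locus is the set of nilpotent elements of $V_d$. It suffices to show, for every $d\ge1$, that its dimension is at most
\[
\dim V_d-d\sum d_i=(d+1)|R^+| .
\]

Choose distinct $t_1,\dots,t_d\in\kk^\times$ and put $t_0=0$, $t_{d+1}=\infty$. For $Y\in V_d$, the form $\omega=Y\,dt/\big(t\prod_{a=1}^d(t-t_a)\big)$ has at most simple poles at $t_0,\dots,t_{d+1}$. Call its residues $Y_a$. Then $Y_0\in\mathfrak u$, and $Y_1,\dots,Y_{d+1}$ determine $Y$. If $Y$ is nilpotent, so are all the $Y_a$. Let $\mathcal F$ be the flag variety of $\g$. Consider the subvariety of $T^*\mathcal F^{d+1}$ of tuples $(\mathfrak b_a,Y_a)_{1\le a\le d+1}$, with $Y_a\in\mathfrak b_a^\perp$, which come from a nilpotent $Y\in V_d$. It maps onto the nilpotent locus, so it is enough to prove that it is isotropic. Let $\mathfrak b_0$ be the standard Borel subalgebra.

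Let $F$ be the function field of a component. By Proposition \ref{kostant}(iii), the generic $Y\in\g\otimes F(t)$ defines a morphism $\mathfrak q$ from $\mathbb P^1_F$ to a partial flag variety, with $Y(t)\in\mathfrak q(t)^\perp$. Let $\eta$ be a $\kk$--derivation of $F$. Then $\eta\mathfrak q$ is a global section of $\g/\mathfrak q$, and the residue theorem for $(\omega,\eta\mathfrak q)$ gives $\sum_a(Y_a,\eta\mathfrak q(t_a))=0$. The pair $(\mathfrak b_a,\mathfrak q(t_a))$ is an $F$--point of a $G$--orbit in a product of two flag varieties, and such orbits are separable. So a single element of $\g\otimes F$ induces both $\eta\mathfrak b_a$ and $\eta\mathfrak q(t_a)$. Since $\eta\mathfrak b_0=0$, we get $\sum_{a\ge1}(Y_a,\eta\mathfrak b_a)=0$. Thus the Liouville form vanishes generically on the component, and so does the symplectic form.
\end{proof}

\begin{lem}\label{orbit}
If $F\in\Sym(\n^-)\otimes\kk$ is a weight vector which vanishes on $\Ad(N(\kk))e$, then $F$ lies in the ideal $(Z)$.
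\end{lem}

\begin{proof}
Let $\mathcal Y$ be the affine space of elements $Y=wE+\sum_{m\ge2}w^mY_m$ with $Y_m\in\g_m$. For $z_{i,j}\in Z$ put $m=jh-d_i+1\ge2$. Then $z_{i,j}(Y)$ is $d\phi_i(E)(Y_m)$ plus a polynomial in $Y_2,\dots,Y_{m-1}$. The form $d\phi_i(E)$ vanishes on $\g_m$ unless $m\equiv1-d_i\pmod h$. By Proposition \ref{kostant}(ii), the linear forms which occur for a given $m$ are a basis of the dual of $\g_m/[\g_{m-1},E]$. Hence $Z$ is part of a coordinate system on $\mathcal Y$.

If $Z$ vanishes at $Y$ and $Y\equiv wE\pmod{w^m}$, then $Y_m\in[\g_{m-1},E]$. So $Y_m$ can be removed by an element of $N$ congruent to $1$ modulo $w^{m-1}$. By successive approximation, the zero locus of $Z$ in $\mathcal Y$ is the orbit of $e$. Therefore $F|_{\mathcal Y}\in(Z)$.

After inverting $f_0,\dots,f_n$, restriction identifies the functions of weight zero with $\kk[\mathcal Y]$. So $(f_0\cdots f_n)^sF\in(Z)$ for some $s$. Now $z_{n,1}$ has weight $-\delta$ and degree $h=\hgt\delta$, so it is a monomial involving exactly the variables $f_0,\dots,f_n$. By Lemma \ref{regular} it is not a zero divisor modulo $(Z)$, and hence $F\in(Z)$.
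\end{proof}

Choose a set $\mathcal B$ of monomials which gives a basis of $(\Sym(\n^-)\otimes\kk)/(Z)$. By Lemma \ref{regular}, the products $bz^a$, with $b\in\mathcal B$ and $z^a=\prod_{z\in Z}z^{a_z}$, form an $\cO$--basis of $\Sym(\n^-)$. Among those of weight $-\beta$, exactly $K(\beta-rj\delta)$ contain a given $z_{i,j}\in Z$ with exponent at least $r$. Summing over this basis of the weight space, we obtain
\begin{equation}\label{count}
\begin{aligned}
\sum|a|&=n\sum_{j,r}K(\beta-rj\delta)-\sum_rK(\beta-r\delta)=A,\\
\sum v_p(a!)&=n\sum_{j,r}v_p(r)K(\beta-rj\delta)-\sum_rv_p(r)K(\beta-r\delta)=A' .
\end{aligned}
\end{equation}
The last equality comes from interchanging $j$ and $r$.

For $z\in Z$, let $D_z\in\cO[N]$ be the function whose value at $g$ is the derivative of $z$ at the point $g^{-1}eg$ in the direction $g^{-1}\partial g$. Define an $\cO$--linear map
\[
\Theta:\Sym(\n^-)_{-\beta}\longrightarrow\cO[N],\qquad
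\Theta(bz^a)(g)=b(g^{-1}eg)\prod_zD_z(g)^{a_z}.
\]

\begin{lem}\label{theta}
The matrix of $\Theta$ has a minor of size $K(\beta)$ and valuation at most $A'$.
\end{lem}

\begin{proof}
For a cocharacter $\chi$ of $T$ and $\tau\in\cO$, put
\[
g_{\chi,\tau}=\prod_{s=0}^{h-1}(\sigma^{-s}\chi)(1-\tau\zeta^sw)^{-1}\in N(\cO).
\]
This element centralizes $e$. By the invariance of $z$, we have $D_z(g_{\chi,\tau}g)=D_z(g_{\chi,\tau})+D_z(g)$. Identifying $\chi$ with its differential,
\[
g_{\chi,\tau}^{-1}\partial g_{\chi,\tau}=\sum_{m\ge1}\sum_{s=0}^{h-1}(\tau\zeta^sw)^m\sigma^{-s}\chi ,
\qquad\text{so}\qquad
D_{z_{i,j}}(g_{\chi,\tau})=h\,\tau^{jh-d_i+1}\,d\phi_i(E)(\chi).
\]
Let $Z'\subset Z$ be the finite set of those $z_{i,j}$ with $j\delta\le\beta$. Since $\kk$ is infinite, Proposition \ref{kostant}(ii) shows that the vectors $(D_z(g_{\chi,\tau}))_{z\in Z'}$ span $\cO^{Z'}$.

Now let $F=\sum_{|a|\le r}F_az^a$ have weight $-\beta$, with each $F_a$ in the $\cO[1/p]$--span of $\mathcal B$. Suppose that $\Theta(F)\in\cO[N]$. Take $r$ successive differences of $\Theta(F)$ under left translation by elements $g_{\chi,\tau}$, and evaluate at $g\in N(\cO)$. The result lies in $\cO$. It is the $r$--fold derivative of the polynomial $\sum_{|a|=r}F_a(g^{-1}eg)z^a$ along $r$ of the above vectors. As these vectors span $\cO^{Z'}$, we get $a!F_a(g^{-1}eg)\in\cO$ whenever $|a|=r$. By Lemma \ref{orbit}, $a!F_a$ lies in the $\cO$--span of $\mathcal B$.

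Applying this to all multiples of an element of the kernel shows that $\Theta$ is injective. Next filter the module $\Theta^{-1}(\cO[N])\subset\Sym(\n^-)_{-\beta}[1/p]$ by the degree in $Z$. Its associated graded module lies in the span of the $bz^a/a!$. By \eqref{count}, the quotient $\Theta^{-1}(\cO[N])/\Sym(\n^-)_{-\beta}$ has length at most $A'$. This length is the least valuation of a minor of size $K(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $u\in\bU^+_\gamma$, and let $y\in U^-_{-\beta}$ be a PBW monomial of length $l$ with symbol $\bar y\in\Sym^l(\n^-)$. Expand $\ad(u)y$ in PBW monomials ordered as $\n^-,\widehat{\mathfrak h},\n^+$. They have length at most $l$. One which contributes to $\langle u,y\rangle_\nu$ has no factor in $\n^+$, and its factors in $\n^-$ are $\hgt(\beta-\gamma)$ simple root vectors. So
\[
\deg\langle u,y\rangle_\nu\le l-\hgt(\beta-\gamma).
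\]
The term of this degree is the value of $\ad(u)\bar y\in\Sym^l(\ag)$ at the linear form $(e,\cdot)+x$.

Put $x_i=\epsilon$ for all $i$. Under the invariant form on $\ag\oplus\cO\partial$, this linear form becomes $e+\epsilon\partial$. The leading term is then the pairing of $u$ with the function
\[
g\longmapsto\bar y\,(g^{-1}eg+\epsilon\,g^{-1}\partial g).
\]
Change the basis of $\Sym(\n^-)_{-\beta}$ to the $bz^a$. Since $Z$ vanishes on the orbit of $e$, the function attached to $bz^a$ is $\epsilon^{|a|}(\Theta(bz^a)+O(\epsilon))$.

Choose rows $u_s\in\bU^+_{\gamma_s}$ which give the minor $\vartheta$ of Lemma \ref{theta}, and let $\Delta$ be the minor of $\Psi$ on the same rows. Its degree is at most $\sum_yl(y)-\sum_s\hgt(\beta-\gamma_s)$. By \eqref{count}, its component of that degree specializes to $\epsilon^A(\vartheta+O(\epsilon))$, up to a unit. The specialization is a monomial in $\epsilon$, so that degree is $A$. Lemma \ref{divides} now gives $\Delta=q\kappa^Ap^{A'}$ with $q\in\cO$. As $x_\delta$ specializes to $h\epsilon$ and $v_p(\vartheta)\le A'$, the constant $q$ is a unit.

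Thus $\Delta$ divides every maximal minor of $\Psi$. By Cramer's rule the chosen rows are a basis of $\cW^\nu$. Finally $\det\iota_\nu=\Xi^\re\Xi^\im/\Delta=\Xi^\re\Xi^0$, by Lemma \ref{const}.
\end{proof}

\section{Specialization to characteristic $p$}

For a dominant weight $\Lambda$, let $W(\Lambda)$ be the reduction to $\kk$ of the lattice $\bU v_\Lambda$ in the integrable highest weight module, and let $L(\Lambda)$ be its irreducible graded quotient. Call $\Lambda$ \emph{restricted} if $\Lambda(\alpha_i^\vee)<p$ for all $i$. Every $\nu\in P$ has the form $\nu^0+p\nu^1$ with $\nu^0$ restricted, and we put
\[
\chi_\nu=e^{p\nu^1}\ch L(\nu^0).
\]
This does not depend on the decomposition. \emph{In this section all highest weights $\nu$ satisfy $p\nmid(\nu+\rho,\delta)$.}

Let $S$ be the localization of $\cR$ at $\mathfrak m=(p,x_0,\dots,x_n)$. We define a labelled graph on $P$. For each positive real root $\gamma$, and integers $r>0$ and $m$ with $(\nu+\rho)(\gamma^\vee)=r+mp$, draw an edge from $\nu$ down to $\nu-r\gamma$, with label
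\[
\ell_{\gamma,r}=x_\gamma+\tfrac12mp\,(\gamma,\gamma)\in\mathfrak m .
\]
The two ends are exchanged by a reflection in the double affine Weyl group, acting by the $p$--dilated dot action. The other $\ell_{\gamma,r}$, and $\kappa$, are units of $S$.

A \emph{sheaf} $B$ consists of free $S$--modules $B^\nu$ of finite rank, zero outside some set $\mu+Q^+$, and surjections $\varrho_\nu:B^\nu\to B^{\partial\nu}$. The targets are defined by induction on $\nu$, as follows. A \emph{section} over a lower set $J$ is a tuple $s=(s_\xi)_{\xi\in J}$, with $s_\xi\in B^\xi$, such that each $\varrho_\xi(s_\xi)$ is the class of $(s_\eta)_{\eta<\xi}$. Let $\Gamma_{<\nu}(B)$ be the module of sections over $\{\xi<\nu\}$. Then $B^{\partial\nu}$ is its quotient by the submodule of those $s$ which satisfy both of the following conditions.
\begin{enumerate}
\item[(R)] For every edge from $\nu$ down to $\xi$, with label $\ell$, we have $s_\xi\in\ell B^\xi$.
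\item[(I)] There is $s'\in\Gamma_{<\nu}(B)_{(p)}$ with $s_{\nu-j\delta}=j\,s'_{\nu-j\delta}$ for all $j\ge1$.
\end{enumerate}
The \emph{canonical sheaf} $B(\xi)$ is zero outside $\xi+Q^+$ and has $B(\xi)^\xi=S$. For $\nu>\xi$ the map $\varrho_\nu$ is a projective cover, so that
\[
\rk B(\xi)^\nu=\dim_\kk B(\xi)^{\partial\nu}/\mathfrak mB(\xi)^{\partial\nu}.
\]
With (I) omitted, this is the construction of Braden and MacPherson \cite{BM}. The main result of the paper is the following.

\begin{thm}\label{main}
Let $p>h$, and let $\lambda\in P$ have level $k$ with $p\nmid k+h^\vee$. Then
\[
\ch M(\lambda)=\sum_{\xi\le\lambda}\rk B(\xi)^\lambda\cdot\chi_\xi .
\]
Consequently, if $(a_{\lambda\xi})$ is the inverse of the unitriangular matrix $(\rk B(\xi)^\lambda)_{\lambda,\xi}$ and $\lambda$ is restricted, then
\[
\ch L(\lambda)=\frac{\sum_{\xi\le\lambda}a_{\lambda\xi}\,e^\xi}{\prod_{\gamma>0}(1-e^{-\gamma})^{\operatorname{mult}\gamma}} .
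\]
\end{thm}

\begin{exa}
Take $\g=\mathfrak{sl}_2$, $p=3$ and $\lambda=\Lambda_0+2\Lambda_1$. Put $\eta=\lambda-2\alpha_0$ and $\xi=\eta-\alpha_1$. Below $\lambda$, the sheaf $B(\xi)$ has rank one at $\xi$ and $\eta$ and vanishes elsewhere. Its sections there are spanned by $(1,1)$ and $(0,x_1+6)$. The edges from $\lambda$ to $\xi$ and $\eta$ have labels $2x_0+x_1+6$ and $x_0$. In $B(\xi)^{\partial\lambda}$ we therefore have $(0,x_1+6)=(2x_0+x_1+6)(1,1)$, and $\rk B(\xi)^\lambda=1$.
\end{exa}

We prove the theorem by showing that the Whittaker lattices form a sheaf, and decomposing it.

\begin{lem}\label{decomp}
Every sheaf $B$ is isomorphic to $\bigoplus_\xi B(\xi)^{\oplus m_\xi}$, where
\[
m_\xi=\rk B^\xi-\dim_\kk B^{\partial\xi}/\mathfrak mB^{\partial\xi}.
\]
\end{lem}

\begin{proof}
The formation of $B^{\partial\nu}$ commutes with direct sums. An isomorphism constructed below $\nu$ therefore identifies the two targets at $\nu$. Over the local ring $S$, a surjection from a free module of finite rank is the direct sum of a projective cover and a free module mapping to zero. Here the latter has rank $m_\nu$, so the isomorphism extends to $\nu$.
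\end{proof}

Fix $\mu$ as in Section 3. In the next proposition, $\cW^\nu$, $\Gamma_J$ and $C_\nu$ are tensored with $S$.

\begin{prop}\label{sheaf}
The modules $\cW^\nu$, with the maps $\cW^\nu\to C_\nu$, form a sheaf $\cW$. Its sections over $J$ are $\Gamma_J$, and $\pi_\nu$ identifies $\cW^{\partial\nu}$ with $C_\nu$.
\end{prop}

\begin{proof}
We first show that $\ker\pi_\nu$ is defined by (R) and (I). By Theorem \ref{free}, $C_\nu$ is the cokernel of an injective map between free modules of equal rank. A free $S$--module is the intersection of its localizations at the primes of height one. So $C_\nu$ embeds in the sum of its localizations at the prime factors of $\Xi^\re\Xi^0$ in $S$. These are among $(p)$ and the labels of the edges going down from $\nu$, and these primes are pairwise distinct.

Let $\ell=\ell_{\gamma,r}$ be such a label, and put $\xi=\nu-r\gamma$. We may assume $\xi\ge\mu$. Comparing linear parts and using \eqref{cdiff}, we see that $c_\nu-c_\eta$ is a unit at $(\ell)$ for every $\eta<\nu$ other than $\xi$. A polynomial in $c$ therefore projects $(\Gamma_{<\nu})_{(\ell)}$ onto $\cW^\xi_{(\ell)}$, and the first map of \eqref{surj} becomes a surjection
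\[
\cW^\xi_{(\ell)}/\ell\,\cW^\xi_{(\ell)}\longrightarrow(C_\nu)_{(\ell)} .
\]
Both sides have length $K(\beta-r\gamma)$, by Theorem \ref{free}, so it is bijective. Since $\cW^\xi$ is free, $\pi_\nu(s)$ vanishes at $(\ell)$ if and only if $s_\xi\in\ell\,\cW^\xi$.

Similarly, both sides of the second map of \eqref{surj} have length $\sum_jv_p(j)K(\beta-j\delta)$, so it too is bijective. By \eqref{cdiff}, $\pi_\nu(s)$ vanishes at $(p)$ if and only if (I) holds.

It remains to identify the sections over $J$, which we do by induction on $|J|$. By the induction hypothesis and the above, $\cW^{\partial\nu}=C_\nu$ for all $\nu\in J$. The elements of $\Gamma_J$ are then sections, by \eqref{fibre}. Conversely, let $s$ be a section and let $\nu$ be maximal in $J$. After subtracting an element of $\Gamma_J$, we may assume that $s$ vanishes on $J\setminus\{\nu\}$. Then $s_\nu$ lies in the image of $\iota_\nu$, and so $s\in\Gamma_J$.
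\end{proof}

By Lemma \ref{decomp}, the multiplicity of $B(\nu)$ in $\cW$ is the rank of $\iota_\nu$ modulo $\mathfrak m$. To compute it we hold the level fixed, and work over $\cR_0=\cR/(x_\delta)=\cO[x_1,\dots,x_n]$.

\begin{lem}\label{integral}
If $y\in\cR_0[1/p]\otimes U^-_{-\beta}$ and $\langle\bU^+_\beta,y\rangle_\nu\subset\cR_0$, then $y\in\cR_0\otimes\bU^-_{-\beta}$.
\end{lem}

\begin{proof}
Let $\bX$ be generated by the divided powers of the $X_\alpha t^j$ with $\alpha\in R^+$ and $j\in\Z$, and let $\bX^-$ be generated by those with $j<0$. By Chevalley's commutator formula, ordered monomials in these divided powers span $\bX$. Hence $\bX v_\nu=\bX^-v_\nu$. The adjoint actions of $\bX$ and $\bH^\pm$ preserve $U$. Those of $\bH^\pm$ also preserve $\bX$, because
\[
\mathcal P_i^\pm(\tau)\,X_\alpha t^j\,\mathcal P_i^\pm(\tau)^{-1}=X_\alpha t^j(1-\tau t^{\pm1})^{-\alpha(\alpha_i^\vee)}
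\]
and the $X_\alpha t^j$ with fixed $\alpha$ commute. Over $\cR_0$ the level is an integer $k$. The usual Heisenberg computation, as in \cite[Section 3]{CJ}, gives
\[
\mathcal P_i^+(\tau)\mathcal P_j^-(\tau')v_\nu=(1-\tau\tau')^{-k(\alpha_i^\vee,\alpha_j^\vee)}\,\mathcal P_j^-(\tau')v_\nu ,
\]
and likewise for products of the $\mathcal P_j^-$. So $\bH^+\bH^-v_\nu=\bH^-v_\nu$. It follows that
\[
\cR_0\,U\bX\bH^-v_\nu=\cR_0\,\bH^-\bX^-U^-v_\nu
\]
is stable under $U$, $\bX$ and $\bH^\pm$. Its top component is $\cR_0v_\nu$.

Modify the bases in Proposition \ref{garland} by using ordinary powers of the $X_{-\alpha}t^j$, $\alpha\in R^+$. Let $\mathcal U^\pm\subset\bU^\pm$ be their spans. We have just shown that the pairing on $\mathcal U^+_\beta\times\mathcal U^-_{-\beta}$ takes values in $\cR_0$. Of two opposite real roots, exactly one now has divided powers, while both sides contain the full lattice of symmetric functions. By Lemma \ref{const} and its proof, the determinant is
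\[
\frac{F^\re F^\im\,\Xi^\re\Xi^\im}{F^\re(F^\im)^2}=\Xi^\re\prod_{j,r}(k+h^\vee)^{nK(\beta-rj\delta)} .
\]
This is a unit of $(\cR_0)_{(p)}$. The coordinates of $y$ in the basis of $\mathcal U^-_{-\beta}$ therefore lie in $(\cR_0)_{(p)}\cap\cR_0[1/p]=\cR_0$.
\end{proof}

\begin{prop}\label{rank}
The rank of $\iota_\nu$ modulo $\mathfrak m$ is the coefficient of $e^\mu$ in $\chi_\nu$.
\end{prop}

\begin{proof}
Adding an element of $pP$ to both $\nu$ and $\mu$ changes $\Psi$ by a translation of the variables $x_i$ which is trivial modulo $p$. So we may assume that $\nu$ is restricted. The dimension of $L(\nu)_\mu$ is the rank modulo $p$ of the pairing at $x=0$ on $\bU^+_\beta\times\bU^-_{-\beta}$.

We claim that $L(\nu)=U^-v_\nu$, so that $\bU^-$ may be replaced here by $U^-$. For $y\in U$ we have
\[
f_i^{(r)}yv_\nu=\sum_{a+b=r}(\ad(f_i^{(a)})y)f_i^{(b)}v_\nu .
\]
In $L(\nu)$ we have $f_i^{(b)}v_\nu=0$ for $b\ge p$, while $f_i^{(b)}\in U$ for $b<p$. So $Uv_\nu=U^-v_\nu$ is stable under the $f_i^{(r)}$. It is also stable under $\bU^+$, and the claim follows.

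Choose a basis of the free $\cR$--module $\cW^\nu$, and let $(y_s)$ be the dual basis. By Theorem \ref{free} and Lemma \ref{const}, it lies in $\cR[1/p\kappa]\otimes U^-_{-\beta}$. Its $\cR$--span contains $U^-_{-\beta}$, and the matrix of $\iota_\nu$ has entries $\langle u,y_s\rangle_\nu\in\cR$. Since $\kappa$ is a unit of $\cR_0$, we may put $x_\delta=0$ and apply Lemma \ref{integral} to each $y_s$. On putting $x=0$, the $y_s$ then span an $\cO$--module lying between $U^-_{-\beta}$ and $\bU^-_{-\beta}$. Both of these pair with $\bU^+_\beta$ with rank $\dim L(\nu)_\mu$ modulo $p$, and hence so does the module between them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu\le\lambda$. By Lemma \ref{decomp} and Propositions \ref{sheaf} and \ref{rank}, we have $\cW\cong\bigoplus_\xi B(\xi)^{\oplus m_\xi}$, where $m_\xi$ is the coefficient of $e^\mu$ in $\chi_\xi$. Comparing ranks at $\lambda$ gives
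\[
K(\lambda-\mu)=\sum_{\mu\le\xi\le\lambda}m_\xi\rk B(\xi)^\lambda .
\]
This is the coefficient of $e^\mu$ in the first identity. The second follows by inversion.
\end{proof}

\begin{rem}
For restricted $\nu$, the module $L(\nu)=Uv_\nu$ has a nondegenerate contravariant form. A graded $\ag$--submodule which does not contain $v_\nu$ is orthogonal to $Uv_\nu$, and so is zero. Hence, for every $\xi\in P$, $\chi_\xi$ is the character of the irreducible graded $\ag_\kk$--module with highest weight $\xi$. Theorem \ref{main} thus says that $\rk B(\xi)^\lambda$ is the multiplicity of this module in the Verma module of $\ag_\kk$ with highest weight $\lambda$.
\end{rem}

\end{document}
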